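# Large Prime Factors and Almost-Primes between Consecutive Squares

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove two unconditional approximations to Legendre's conjecture. For each $\theta<9/10$ and all large $x$, the interval $(x,x+\sqrt x]$ contains an integer with a prime factor exceeding $x^\theta$. The best published exponent is $0.7428$. For each $k\ge 11$ and all large $x$, the same interval contains a product of exactly $k$ distinct primes.

Both results hold in intervals of length $o(\sqrt x)$. They follow from a Type II estimate that passes the square-root barrier for Dirichlet polynomials, which we prove by counting closed walks on a graph of fractions.

# 1. Introduction

> *"No room! No room!" they cried out when they saw Alice coming. "There's plenty of room!" said Alice indignantly.*
> (Lewis Carroll, *Alice's Adventures in Wonderland*)

## 1.1 A short history of the problem

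Legendre conjectured that a prime lies between any two consecutive squares. Dudek's thesis [7] approaches this from two directions. It finds a prime between $n^3$ and $(n+1)^3$ once $n\ge\exp(\exp(33.3))$. On the Riemann hypothesis, it also finds one in $(x-\frac4\pi\sqrt x\log x,x]$, and Carneiro, Milinovich and Soundararajan [5] later lowered the constant to $22/25$. Without that hypothesis, Baker, Harman and Pintz [2] reached intervals of length $x^{0.525}$, and Li [17] has obtained $x^{0.52}$.

A formal proof of the Riemann hypothesis has recently been released (see Banks [3]). We shall not use it. The gaps that it yields have order $\sqrt x\log x$, which is too long for Legendre's problem.

For intervals of length $\sqrt x$ there are two classical substitutes for a prime. The first is an integer with a prime factor exceeding $x^\theta$. Ramachandra [22] began this line of work in 1969, and forty years of improvements led to the value $\theta=0.7428$ of Baker and Harman [1]. Much more is known for slightly longer intervals. For length $x^{1/2+\varepsilon}$, a method going back to Jutila [15] now gives any $\theta<35/36$ (Li [18]). Merikoski [21] obtained $\theta=18/19$ for length $\sqrt x(\log x)^{1.39}$. He asked at what length the drop in the exponent becomes necessary, and noted that length $C\sqrt x$ was beyond his method.

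The second substitute is an integer with few prime factors. Chen [6] found one with at most two between any large consecutive squares, and Campbell [4] found one with at most three between all of them. Prescribing the *exact* number of prime factors runs into the parity problem of sieve theory. Matomäki and Teräväinen [20] found products of exactly three primes in intervals of length $\sqrt x(\log x)^{1.55}$. We know of no published result of this kind between squares, for any fixed number of factors.

## 1.2 Motivation: the square-root barrier

Suppose that we count products $an\in(x,x+h]$ with arbitrary bounded coefficients, where $a\asymp A$, $n\asymp Y$ and $AY=x$. Perron's formula leads to an integral of length $T=x/h$. The Cauchy–Schwarz inequality and the mean value theorem then give a bound of order
$$h(1+T/A)^{1/2}(1+T/Y)^{1/2}.$$
When $h=o(\sqrt x)$, one of $A$ and $Y$ is much smaller than $T$, and this is worse than trivial. The loss comes from replacing the sparse set of points $x/a$ by a continuum. We shall instead keep the sum over $a$ and apply Poisson summation. This leaves correlations twisted by $e(kx/n)$, and our main task is to bound them.

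## 1.3 Summary of results

Section 2 bounds the twisted correlations. Section 3 deduces a Type II estimate for intervals shorter than $\sqrt x$. In Section 4 we prove the following for all sufficiently large $x$.

* For fixed $k\ge11$, the interval $(x,\,x+\sqrt x(\log x)^{-1/3}]$ contains a product of exactly $k$ distinct primes (Theorem 4.1).
* For fixed $\theta<9/10$, the interval $(x,\,x+\sqrt x\exp(-(\log x)^{1/10})]$ contains an integer with a prime factor greater than $x^\theta$ (Theorem 4.2).

We do not prove Legendre's conjecture itself, and we have not computed how large $x$ must be. Section 5 lists some open problems.

Several ideas are borrowed. Our graph is an arithmetic form of the Kikuchi matrices of Wein, El Alaoui and Moore [23], as used by Guruswami, Kothari and Manohar [11] to refute semirandom systems of constraints. Here the phases $e(kx/n)$ replace their random signs. High traces of graphs defined by prime divisibility appear in the work of Helfgott and Radziwiłł [13]. Lemma 3.2 follows Matomäki and Radziwiłł [19]. The flexible cofactor in Section 4.2 is due to Jutila [15], and its geometric shape to Merikoski [21]. The sieve is Harman's [12], with a truncated Möbius sum in the spirit of [8] and [10].

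Throughout, $x$ is large, $L=\log x$ and $e(t)=e^{2\pi it}$. We write $n\sim N$ for $N<n\le2N$, and the letter $p$ always denotes a prime.

# 2. Twisted Correlations

> *"Would you tell me, please, which way I ought to go from here?"*

## 2.1 The correlation estimate

Let $s\ge2$ and $\ell\ge1$ be integers, and let $N\ge\max(2^s,L^2)$. Put $P_i=2^iN$ for $1\le i<s$ and $P_s=N^{2s}$. Let $\mathcal P_i$ be the set of primes $p\sim P_i$ with $p\equiv1\pmod 4$, and let $\mathcal P$ be the union of these sets. The congruence serves only to keep these primes apart from others chosen in Section 4.

Let $\mathcal M$ be the set of products $p_1\cdots p_s$ with $p_i\in\mathcal P_i$, and put
$$M=P_1\cdots P_s,\qquad W=N^{4s},\qquad \nu=\lceil \ell\log W\rceil,\qquad \Delta=\nu\ell^{1-s}.$$
Then $|\mathcal M|\le M$, and $M<m\le2^sM\le W$ for $m\in\mathcal M$. We always assume that
$$W^\nu\le x^{1/1000}.\tag{2.1}$$
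This forces $\ell\le L$, so that $|\mathcal P_i|\ge2\ell$. If $\beta$ is supported on integers with no prime factor in $\mathcal P$, we write
$$f(n)=\sum_{mb=n,\ m\in\mathcal M}\beta(b).\tag{2.2}$$
This sum has at most one non-zero term.

**Theorem 2.1.** *Let $K>0$, $1\le H\le N$ and $J\ge1$, and put $\vartheta(k)=(1+|k|/K)^{-2}$. Let $\mathfrak m=-\mathfrak m$ be a set of integer pairs $(k,j)$ with $0<|k|\le N$ and $0<|j|\le H$. Suppose that on each line through the origin, the sum of $\vartheta(k)$ over the points of $\mathfrak m$ is at most $J$.*

*Let $\beta$ be as above and supported in $[x^{0.49},B]$, where $B\le x^{0.51}$, with $|\beta|\le L^2$. Then for real $\tau$ and any coefficients $|c_{k,j}|\le\vartheta(k)$,*
$$\sum_{(k,j)\in\mathfrak m}c_{k,j}\sum_n f(n)\overline{f(n+j)}\,n^{i\tau}e\Big(\frac{kx}{n}\Big)\ll 4^sM\|\beta\|_2^2\big(J+\sqrt{HK\Delta}+K\Delta\big)+BL^4 .$$

The gain lies in the factor $\Delta$, which is small when $\ell$ and $s$ are large.

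## 2.2 Proof of the correlation estimate

We use van der Corput's test [14, Ch. 8]: if $|\Phi''|\asymp\lambda$ on $[Z,2Z]$, then $\sum_{y\sim Z}e(\Phi(y))\ll Z\lambda^{1/2}+\lambda^{-1/2}$.

**Lemma 2.2.** *Let $x^{0.48}\le Z\le x^{0.51}$.*

*(i) If $|\Phi''|\asymp\sigma x/Z^3$ on $[Z,2Z]$, where $x^{-0.01}\le\sigma\le x^{0.01}$, then $\sum_{y\sim Z}e(\Phi(y))\ll Zx^{-1/5}$.*

*(ii) If $x\le|X|\le x^{1.005}$, $\mathcal G$ is a set of positive integers up to $x^{0.005}$, and $|a_g|,|b_y|\le1$, then*
$$\sum_{g\in\mathcal G}\sum_{y\sim Z}a_gb_y\,e\Big(\frac X{gy}\Big)\ll Z|\mathcal G|^{1/2}.$$

*Proof.* Part (i) is the test with $x^{-0.54}\le\lambda\le x^{-0.43}$. For (ii), apply the Cauchy–Schwarz inequality in $y$. The terms with $g\ne g'$ are covered by (i) with $\sigma=|X/x|\,|1/g-1/g'|$. ∎

We now build the graph. Let $\mathcal Q$ be the set of products of $\ell$ distinct primes from each of $\mathcal P_1,\dots,\mathcal P_s$. The vertices are the positive reduced fractions $z=b/q$ with $q\in\mathcal Q$.

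Suppose that $m,m'\in\mathcal M$, $m'\mid q$, $(m,q)=1$ and $(k,j)\in\mathfrak m$. We draw an edge labelled $(m,m',k,j)$ from $z$ to
$$z'=z+\frac j{qm},$$
provided that the reduced denominator of $z'$ is $q'=qm/m'$. In this case $z'=b'/q'$, where
$$m'b'=mb+j.\tag{2.3}$$
The reverse of this edge is also an edge, with label $(m',m,-k,-j)$. At most $W^3$ edges leave any vertex.

Since $|z'-z|<1/q$, no edge crosses an integer. The graph therefore splits into blocks $\mathcal V_y$, consisting of the vertices in $(y,y+1)$. Each block is a translate of $\mathcal V_0$ as a labelled graph, and $|\mathcal V_0|\le W^{2\ell}\le e^{2\nu}$.

Along a walk we keep a running total $u$. It starts at $0$ and increases by $k/(qm)$ at each step. The *weight* of the walk is the product of the numbers $\vartheta(k)$.

**Lemma 2.3.** *The walks of length $2\nu$ which start at a given vertex and end with $u=0$ have total weight at most $\lambda^{2\nu}$, where*
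$$1\le\lambda\ll(2\ell)^s\big(J+\sqrt{HK\Delta}+K\Delta\big).$$

*Proof.* The denominator of $u$ is always square-free. Let $\phi$ be the number of primes of $\mathcal P_s$ which divide this denominator but not $q$.

Consider a step from $(z,u)$ to $(z',u')$, and let $p\mid m$ and $p'\mid m'$ be the primes lying in $\mathcal P_s$. Call the step *clean* if $p'$ does not divide the denominator of $u'$. Call it *old* if $p$ divides the denominator of $u$. No other prime of $\mathcal P_s$ changes its contribution to $\phi$, so
$$\phi'-\phi=1-1_{\rm clean}-1_{\rm old}.$$
In particular $\phi\le2\nu$ throughout. We bound the weight of each kind of step from a fixed $(z,u)$.

*All steps.* There are $\ell^s$ choices of $m'$. Given $m'$ and $j$, equation (2.3) fixes $m$ modulo $m'$, which leaves at most $2^s$ choices of $m$. As $\sum_{k\neq0}\vartheta(k)\le2K$, the total weight is at most $4HK(2\ell)^s$.

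*Clean steps.* The number $ju-kz=ju'-kz'$ is integral at $p'$. Since $p'z$ is a unit at $p'$ and $p'u$ is integral there, the ratio $k/j$ is determined modulo $p'$. As $p'>2N^2$, all admissible pairs $(k,j)$ for this $p'$ lie on one line through the origin. The total weight is therefore at most $J(2\ell)^s$.

*Old steps.* There are at most $2\nu$ choices of $p$ and $\ell$ choices of $p'$. Write $m=pm_0$, so that $m_0\le N^{2s-2}$. By (2.3), the ratio $j/m_0$ is determined modulo $p'$. As $p'>2N^{2s-1}$, it is determined as a rational number. It is in lowest terms, because the prime factors of $m_0$ exceed $|j|$. Hence $m$ and $j$ are determined, and so is $m'=(mb+j,qm)$. The total weight is at most $4\nu\ell K$.

*Steps that are both old and clean.* Here $k$ is determined as well, so the total weight is at most $2\nu\ell$.

Now multiply the weight of each step by $\xi^{\phi'-\phi}$, where $\xi>0$. This does not alter the weight of a walk that begins and ends with $u=0$. The modified weights of the steps from any state sum to at most
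$$\lambda=4HK(2\ell)^s\xi+J(2\ell)^s+4\nu\ell K+2\nu\ell/\xi .$$
The choice $\xi^2=\nu\ell/(HK(2\ell)^s)$ gives the lemma. ∎

*Proof of Theorem 2.1.* Give the edge labelled $(m,m',k,j)$ from $b/q$ the value $c_{k,j}m^{i\tau}e(kx/(mb))$. Let $\mathbf A_y$ be the matrix on $\mathcal V_y$ whose $(z,z')$ entry is the sum of the values of the edges from $z$ to $z'$.

Let $x^{0.48}\le Z\le B$. Expand $\sum_{y\sim Z}\operatorname{tr}\big((\mathbf A_y\mathbf A_y^*)^\nu\big)$ as a sum over closed walks of length $2\nu$ in $\mathcal V_0$. In absolute value, a walk contributes at most its weight times
$$\Big|\sum_{y\sim Z}e(\Phi(y))\Big|,\qquad \Phi(y)=x\sum_{i=1}^{2\nu}\frac{k_i}{q_im_i(y+\zeta_i)},$$
where $\zeta_i\in(0,1)$ is one end of the $i$th edge. If $u$ is the final running total, then
$$\Phi''(y)=2xu/y^3+O(x\nu N/y^4).$$
The denominator of $u$ is at most $W^{\ell+2\nu}\le x^{0.003}$, and $|u|\le 2\nu N$. So Lemma 2.2(i) applies whenever $u\ne0$. At most $W^{6\nu}\le x^{0.006}$ walks start at each vertex. Using Lemma 2.3 for those with $u=0$, we obtain
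$$\sum_{y\sim Z}\|\mathbf A_y\|^{2\nu}\ll Z(e\lambda)^{2\nu}.$$
Hence $\|\mathbf A_y\|\le e^4\lambda$ for all but $O(BW^{-6\ell})$ integers $y\in(x^{0.48},B]$. For the exceptions we use $\|\mathbf A_y\|\le W^3$.

Let $E$ be the sum in the theorem. Each of its non-zero terms is a solution of (2.3). In such a solution $(m,m')=1$, since a common prime factor would divide $j$. The term therefore gives one edge $b/(q_0m')\to b'/(q_0m)$ for each product $q_0$ of $\ell-1$ distinct primes from each $\mathcal P_i$, none dividing $mm'$. The number of these is
$$\Lambda=\prod_{i\le s}\binom{|\mathcal P_i|-2}{\ell-1}.$$
Consequently $\Lambda E$ is the bilinear form of $\bigoplus_y\mathbf A_y$ at the vectors $b/q\mapsto\beta(b)b^{i\tau}$ and $b/q\mapsto\overline{\beta(b)}$. Both vectors are supported on blocks with $x^{0.48}<y\le B$, and both have squared norm $|\mathcal Q|\,\|\beta\|_2^2$. An exceptional block contributes at most $W^{3+2\ell}L^4$. Thus
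$$\Lambda E\ll\lambda|\mathcal Q|\,\|\beta\|_2^2+BL^4 .$$
Finally, for $n\ge2\ell$ we have
$$\binom n\ell\Big/\binom{n-2}{\ell-1}=\frac{n(n-1)}{\ell(n-\ell)}\le\frac{2n}\ell.$$
So $|\mathcal Q|/\Lambda\le(2/\ell)^sM$, and the theorem follows. ∎

# 3. A Type II Estimate

> *"Oh, how I wish I could shut up like a telescope!"*

## 3.1 Statement of the estimate

We keep the notation of Section 2, including (2.1), and suppose that
$$L^{10}\le Q\le\exp(L^{1/9}),\qquad s\le L^{1/10},\qquad4^s\le Q,\qquad N=Q^{3000},\qquad P_0=Q^{200}.$$
Let $\mathcal I$ be a subinterval of $[\exp(L^{4/5}),x^{1/10}]$, and let
$$\sqrt x\,Q^{-1000}\le A\le\sqrt x\,Q^{-500}.\tag{3.1}$$
Let $|\alpha|,|\gamma|\le1$. Suppose that $\alpha$ is supported on $a\sim A$, and that $\gamma$ is supported on integers with no prime factor in $\mathcal P$ and none up to $Q^5$. Put
$$\beta(b)=\sum_{\substack{p_0pc=b\\ p_0\sim P_0,\ p\in\mathcal I}}\gamma(c),$$
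and define $f$ by (2.2). The primes of $\mathcal P$ lie between $2P_0$ and $\exp(L^{4/5})$, so none of them divides an integer in the support of $\beta$. Also $|\beta|,|f|\le L^2$ on $[1,x]$.

Choose $\delta\le L^4$ such that
$$\sum_a|\alpha(a)|^2\le\delta A,\qquad\sum_{b\le y}|\beta(b)|^2\le\delta y\quad(x^{0.49}\le y\le x^{0.51}).$$
The value $\delta=L^4$ is always allowed. Fix a smooth $w\ge0$, supported in $(0,1)$, with $\int w=1$, and put
$$S(h)=\frac1h\sum_{a,n}\alpha(a)f(n)\,w\Big(\frac{an-x}h\Big).$$

**Theorem 3.1.** *Let $\sqrt x\max(Q^{-1},\Delta^{1/2})\le h\le h_1\le xQ^{-100}$, where $h_1/h$ is a power of two. Then*
$$S(h)-S(h_1)\ll2^s\delta\Big(\frac{x\Delta}{h^2}\Big)^{1/4}+\frac1Q .$$

## 3.2 A mean value

Put $Y=x/A$ and $T_1=Y/P_0^2$. Split $\mathcal I$ into $O(L)$ intervals, each contained in some $(P,2P]$. For $p$ in such an interval, discard the terms with $c>3Y/(MP_0P)$. This does not change $f(n)$ for $n\le3Y$, and so it does not change $S(h)$. From now on $f$ is supported on $n\le QY$.

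We recall three bounds for $D(t)=\sum_{n\le X}a_nn^{it}$ from [14, Theorems 9.1, 9.4 and 9.6]. If $T\ge2$ and $\mathcal T\subset[-T,T]$ is $1$-spaced, then
$$\int_{-T}^T|D(t)|^2dt\ll(T+X)\sum|a_n|^2,\tag{3.2}$$
$$\sum_{t\in\mathcal T}|D(t)|^2\ll\big(X+\min(T,|\mathcal T|\sqrt T)\big)\log(TX)\sum|a_n|^2.\tag{3.3}$$
We also use the Vinogradov–Korobov region [9, 16]. For an absolute $c_0>0$, a Dirichlet $L$-function of modulus $q$ has no zero $\sigma+it$ with $|t|\ge10$ and
$$\sigma\ge1-\frac{c_0}{\log q+(\log|t|)^{2/3}(\log\log|t|)^{1/3}}.$$

**Lemma 3.2.** *Let $\chi$ have modulus at most $Q^5$, and let $F(t)=\sum_nf(n)\chi(n)n^{it}$. For $|\tau|\le x^{3/2}$,*
$$\int|F(t+\tau)|^2(1+|t|/T_1)^{-4}\,dt\ll Y^2Q^{-32},$$
*where the integral is over all $t$ such that $|t+\tau|\ge Q^{40}$ or $|t|>Y$.*

*Proof.* By (3.2) on dyadic ranges, the part with $|t|>Y/P_0$ is $O(Y^2Q^2L^4P_0^{-4})$. For the rest, write $F$ as a sum of $O(L)$ products $F_0F_1F_2$. Here $F_0$ is the sum over $p_0$, $F_1$ is the sum over $p$ in one of our intervals, and $F_2$ is the sum over $mc$. The polynomials $F_1F_2$ and $F_0F_2$ have coefficients at most $L$, and lengths at most $QY/P_0$ and $QY/P$ respectively.

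By (3.2), the set where $|F_0|\le P_0^{9/10}$ contributes
$$\ll P_0^{9/5}(QY/P_0)^2L^2=Y^2Q^{-38}L^2.$$

The integral over the remaining set is bounded by a constant times a sum over a $1$-spaced subset $\mathcal T$. Apply (3.3) to $F_0^r$, where $r=\lceil\log Y/\log P_0\rceil$. This gives $|\mathcal T|P_0^{9r/5}\ll L(2P_0)^rr!\,P_0^r$. Since $2r\le P_0^{1/100}$, we get $|\mathcal T|\ll L(YP_0)^{0.21}\ll Y^{1/4}$.

On $\mathcal T$ we have $Q^{40}\le|t+\tau|\le x^2$. Apply Perron's formula to the logarithmic derivative of the $L$-function, truncated at height $Q^{30}$, and move the contour to $\sigma=1-L^{-0.68}$. No zero or pole is met, and the logarithmic derivative is $O(L^2)$ on the contour. As $P^{-L^{-0.68}}\ll\exp(-L^{0.12})$, partial summation gives $F_1(t+\tau)\ll PQ^{-25}$.

Finally apply (3.3) to $F_0F_2$, noting that $|\mathcal T|\sqrt Y\ll Y/P$. The sum over $\mathcal T$ is $O(Y^2Q^{-48}L^3)$. Adding the $O(L)$ products costs a factor $O(L^2)$, and the lemma follows. ∎

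## 3.3 Proof of the Type II estimate

Let $w_0(u)=w(u)-\frac12w(u/2)$, so that $\int w_0=0$. For any $h$ in the range of the theorem, put $H=h/A$ and $K=Y/h$. Then
$$H\ge Q^{499},\qquad K\le Q^{1001},\qquad HK\le Q^{2000},\qquad K/H=x/h^2\le\min(Q^2,\Delta^{-1}).$$
Fix a smooth $V\ge0$, supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$, and put
$$\Sigma=\sum_aV\Big(\frac aA\Big)\Big|\sum_nf(n)\,w_0\Big(\frac{an-x}h\Big)\Big|^2 .$$
By the Cauchy–Schwarz inequality, $|S(h)-S(2h)|^2\ll\min(\delta,1)\,\Sigma/(hH)$. We shall prove that
$$\Sigma\ll hH\big(4^s\delta\sqrt{K\Delta/H}+Q^{-3}\big).\tag{3.4}$$
The theorem then follows on summing over the $O(L)$ scales $h,2h,4h,\dots,h_1/2$, since the first terms form a geometric series.

Expand the square, apply Poisson summation in $a$, and substitute $a=(x+hu)/n$. With $T=x/h$, this gives
$$\Sigma=\frac hY\sum_{k,j}\sum_nf(n)\overline{f(n+j)}\,e\Big(\frac{kx}n\Big)\Psi\Big(\frac nY;\frac kK,\frac jH\Big),$$
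where
$$\Psi(v;\xi,\eta)=\frac1v\int V\Big(\frac{1+u/T}v\Big)w_0(u)\,w_0\Big(u+\eta\,\frac{1+u/T}v\Big)e\Big(\frac{\xi u}v\Big)du .$$
A term vanishes unless $n$ and $n+j$ lie in $[Y/3,3Y]$ and $|j|\le4H$. Integration by parts shows that $\Psi$ and each of its partial derivatives are $O((1+|\xi|)^{-2})$. In particular, each pair $(k,j)$ contributes $O(hL^4\vartheta(k))$.

**The terms with $k=0$.** These add up to $\Sigma$ with the sum over $a$ replaced by an integral. By Plancherel's theorem for the Mellin transform, they are
$$\ll\frac A{T^2}\int|F(t)|^2\Big|\int w_0(u)(1+u/T)^{-1-it}du\Big|^2dt,$$
with $\chi=1$. The inner integral is $O((1+|t|/T)^{-2})$. It is also $O((1+|t|)/T)$, because $\int w_0=0$. We have $Q^{100}\le T=Y/H\le T_1$. Using $|F|\le QYL^2$ for $|t|<Q^{40}$ and Lemma 3.2 elsewhere, we get a total of $O(hHQ^{-32})$.

**Truncation.** If $K<Q^{-2}$, the terms with $k\ne0$ are $O(hHL^4K^2)$, and (3.4) follows. We may therefore assume $K\ge Q^{-2}$, so that $4H\le N$. The terms with $|k|>N$ are $O(hHL^4K^2/N)$, which is acceptable.

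If $kj\neq0$, write $k/j=k_0/j_0$ in lowest terms with $j_0\ge1$. Call the pair *major* if $j_0\le Q^5$ and $|k_0|\le Q^5K/H$, and *minor* otherwise.

**The minor pairs and the terms with $j=0$.** By the support of $\Psi$, we may restrict $\beta$ to $[Y/(3W),B]$, where $B=3Y/M$. Mellin inversion gives
$$\Psi\Big(v;\frac kK,\frac jH\Big)=\int c_{k,j}(\tau)\,v^{i\tau}\frac{d\tau}{1+\tau^2},\qquad c_{k,j}(\tau)\ll\vartheta(k).$$
For $j=0$ and $k\ne0$ we use $|f(mb)|^2=|\beta(b)|^2$ and Lemma 2.2(ii) with $\mathcal G=\mathcal M$. These terms total $O(hKL^4M^{-1/2})=O(h)$.

On a line of minor pairs, the sum of $\vartheta(k)$ is at most
$$\min(8H/j_0,\ 2K/|k_0|)\le8HQ^{-5}.$$
Apply Theorem 2.1 with this value of $J$, and with $4H$ in place of $H$. The minor pairs contribute
$$\ll4^s\delta hH\big(Q^{-5}+\sqrt{K\Delta/H}\big)+h,$$
which is acceptable in (3.4).

**The major pairs.** These lie on at most $2Q^{12}$ lines. On such a line, $|j|\le4H$ implies $|k|\le N$, so the truncation has removed nothing. It suffices to show that each line contributes $O(hHQ^{-15})$. We may include the point $(0,0)$ at a cost of $O(hL^4)$.

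Put $\tau=-2\pi xk_0/j_0$ and $f_\tau(n)=f(n)n^{i\tau}$. Then $2Y\le|\tau|\le x^{3/2}$, and the line contributes
$$\frac hY\sum_{n'\equiv n\ (\mathrm{mod}\ j_0)}f_\tau(n)\overline{f_\tau(n')}\,\Theta_n(n'),$$
where, for real $j$,
$$\Theta_n(n+j)=\Psi\Big(\frac nY;\frac{jk_0}{j_0K},\frac jH\Big)\,e\Big(\frac{xk_0}{j_0}\Big(\frac jn-\log\Big(1+\frac jn\Big)\Big)\Big).$$
Since $xH/Y^2=1/K$, we have $\Theta_n'\ll1/H+|k_0|/K\ll Q^5/H$. As $Y/T_1=Q^{400}$, it follows that
$$\Theta_n(n')=T_1\int_0^\infty\Theta_n(y)\,w\Big(T_1\log\frac{n'}y\Big)\frac{dy}y+O\Big(\frac{Q^{405}}H\Big).$$
The error occurs only when $n\asymp Y$ and $n'-n\ll H$. Its total is $O(hL^4Q^{405})$, which is acceptable.

The support of $f$ is coprime to $j_0$, so we may detect the congruence by characters. For each $y$ there are $O(H)$ values of $n$, and $y\asymp Y$. By the Cauchy–Schwarz inequality, what remains is
$$\ll\frac{hHL^2}Y\max_{\chi\bmod j_0}\Big(T_1^2\int_0^\infty\Big|\sum_{n'}f_\tau(n')\chi(n')\,w\Big(T_1\log\frac{n'}y\Big)\Big|^2\frac{dy}y\Big)^{1/2}.$$
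By Plancherel's theorem and Lemma 3.2, the expression in the outer brackets is $O(Y^2Q^{-32})$. So the line contributes $O(hHQ^{-15})$. This proves (3.4) and Theorem 3.1. ∎

# 4. Integers between Consecutive Squares

> *"One side will make you grow taller, and the other side will make you grow shorter."*

In this section $h_1$ denotes the number in $(\frac12xQ^{-100},xQ^{-100}]$ for which $h_1/h$ is a power of two. Since $\log Q\le L^{1/9}$, the prime number theorem with the classical error term counts primes of size between $x^{1/10}$ and $x$ in intervals of relative length $h_1/x$.

## 4.1 A prescribed number of prime factors

**Theorem 4.1.** *Let $k\ge11$. For all sufficiently large $x$, the interval $(x,x+\sqrt x(\log x)^{-1/3}]$ contains a product of exactly $k$ distinct primes.*

*Proof.* Take
$$Q=L^{10},\qquad s=7,\qquad \ell=\lfloor L^{0.99}\rfloor,\qquad h=\sqrt x\,L^{-2/5}.$$
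Then $\log W\asymp\log L$, so (2.1) holds and $\Delta=L^{-4.95+o(1)}$.

Let $A=\sqrt x\,Q^{-500}$ and $\mathcal I=[x^{1/20},x^{1/10}]$. Let $\alpha$ be the indicator of the primes $a\sim A$, and $\gamma$ that of the primes $c\ge x^{1/3}$. Then $\beta$ takes only the values $0$ and $1$, and Chebyshev's bound allows $\delta\ll1/L$. Theorem 3.1 gives $S(h)-S(h_1)\ll L^{-2.03}$. On the other hand, summing over $c$ by the prime number theorem gives
$$S(h_1)\gg\frac1L\sum_{a,m,p_0,p}\frac1{amp_0p}\gg\frac1{L^2(\log L)^8}.$$
So $S(h)>0$. Thus $(x,x+h]$ contains a number $amp_0pc$, which is a product of eleven distinct primes, all greater than $L$.

For general $k$, let $d$ be the product of the first $k-11$ primes. Apply the result just proved at $x/d$, and multiply by $d$. ∎

## 4.2 A large prime factor

**Theorem 4.2.** *Let $\theta<9/10$. For all sufficiently large $x$, the interval*
$$\big(x,\ x+\sqrt x\exp(-(\log x)^{1/10})\big]$$
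*contains an integer with a prime factor greater than $x^\theta$.*

We take
$$Q=\exp(L^{1/9}),\qquad s=\lfloor L^{1/10}\rfloor,\qquad\ell=\lfloor L^{1/2}\rfloor,\qquad h=\sqrt x\exp(-L^{1/10}).$$
Then $\log W\ll L^{0.22}$, so (2.1) holds and $\Delta=L^{-s/2+o(s)}$. The bound in Theorem 3.1 becomes $L^{-s/8+o(s)}$.

Fix $0<\varepsilon<10^{-5}$ with $9/10-3\varepsilon>\theta$, and put $\eta=1/10+2\varepsilon$. Let $G_i=x^{\eta/2^i}$, and let $I\ll\log L$ be the last index with $G_I\ge Q^{10}$. Then $G_I<Q^{20}$. We let $d$ run, with multiplicity, over the products
$$d=mp_0p\,g_1\cdots g_I.$$
Here $m\in\mathcal M$, $p_0\sim P_0$, $p\sim\exp(L^{4/5})$, and the $g_i\sim G_i$ are primes congruent to $3$ modulo $4$. We have $d=x^{\eta+o(1)}$ and
$$D:=\sum_d\frac1d\ge L^{-s/9-o(s)}.$$

For an arithmetic function $\rho$ and $y\in\{h,h_1\}$, put
$$\langle\rho\rangle_y=\frac1y\sum_{d,r}\rho(r)\,w\Big(\frac{dr-x}y\Big).$$
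Only $r=R^{1+o(1)}$ occur, where $R=x^{9/10-2\varepsilon}$. It is therefore enough to show that $\langle1_{\mathbb P}\rangle_h>0$, where $1_{\mathbb P}$ is the indicator of the primes.

Call $\rho$ *regular* if $\langle\rho\rangle_h-\langle\rho\rangle_{h_1}=o(D/L)$. Let $\rho_z$ be the indicator of the integers with no prime factor below $z$, and set
$$z_0=\exp(L^{19/20}),\qquad z=x^{1/10},\qquad U=x^{2/5-\varepsilon}.$$

**Lemma 4.3.** *Let $a_1$ and $a_2$ be bounded by a constant times the divisor function, and supported on integers with no prime factor below $z_0$.*

*(i) If $a_1$ is supported in $[U,Uz]$, then $\langle a_1*a_2\rangle_h-\langle a_1*a_2\rangle_{h_1}\ll DL^{-C}$ for every fixed $C$.*

*(ii) If $a_1$ is real and supported in $[1,U)$, then $a_1*\rho_{z_0}$ is regular.*

*Proof.* (i) Write $r=r_1r_2$, and restrict to a dyadic range $r_1\sim R_1$. The subproducts of the $G_i$ are exactly the powers of $G_I$ up to $x^\eta/G_I$. We have $R_1\le x^{1/2-\varepsilon}$ and $R_1x^\eta\gg x^{1/2+\varepsilon}$. Hence there is a set $\mathcal S$ of indices with
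$$\sqrt x\,Q^{-700}\le R_1\prod_{i\in\mathcal S}G_i\le\sqrt x\,Q^{-680}.$$
Put $a=r_1\prod_{i\in\mathcal S}g_i$ and $c=r_2\prod_{i\notin\mathcal S}g_i$. Then $a$ lies in $O(I)$ dyadic ranges satisfying (3.1), and $c$ has no prime factor in $\mathcal P$ and none up to $Q^5$. The resulting coefficients are at most $L^I\exp(O(L^{1/20}))=L^{o(s)}$. After normalising them, Theorem 3.1 bounds the difference by $L^{-s/8+o(s)}\ll DL^{-C}$.

(ii) We may assume $a_1\ge0$. The fundamental lemma of the sieve [14, Lemma 6.3] gives weights $|\lambda^\pm(t)|\le1$, supported on $t\le x^\varepsilon$, such that $1*\lambda^-\le\rho_{z_0}\le1*\lambda^+$ and
$$\sum_t\frac{\lambda^\pm(t)}t=\big(1+O(\exp(-\varepsilon L^{1/20}))\big)\prod_{p<z_0}\Big(1-\frac1p\Big).$$
For $q=dr_1t\le x^{1/2+3\varepsilon}$, Poisson summation gives
$$\frac1y\sum_nw\Big(\frac{qn-x}y\Big)=\frac1q\sum_k\int w(u)\,e\Big(\frac{k(x+yu)}q\Big)du .$$
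The terms with $k=0$ do not depend on $y$. Their totals for the two signs differ by $O(DL^2\exp(-\varepsilon L^{1/20}))$.

Write $q=g_5v$. The terms with $k\ne0$ are negligible unless $|k|\le x^{4\varepsilon}$ and $v>x^{0.48}$. By Lemma 2.2(ii), with $g=g_5$, those that remain total $O(x^{4\varepsilon+o(1)}G_5^{-1/2})=O(x^{-0.001})$. ∎

Part (i) still holds if we impose boundedly many conditions $\varphi<\psi$, where $\varphi$ depends on the variables making up $r_1$ and $\psi$ on those making up $r_2$. To see this, replace the values of $\varphi$ and $\psi$ by their ranks in the combined list of values. These are positive integers up to $x^2$, so
$$1_{\varphi<\psi}=\int_0^1\Big(\sum_{1\le n\le x^2}e(-nt)\Big)e(t\psi)\,e(-t\varphi)\,dt.$$
Each condition therefore costs only a factor $O(L)$.

**Lemma 4.4.** *If $\lambda$ is real, bounded and supported in $[1,U)$, then $\rho_z\cdot(1*\lambda)$ is regular.*

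*Proof.* The value of this function at $r$ is
$$\sum_{tvn=r}\lambda(t)\rho_z(t)\mu(v)\rho_{z_0}(n),$$
where $v$ is composed of primes in $[z_0,z)$. The terms with $tv<U$ are covered by Lemma 4.3(ii).

If $tv\ge U$, take the primes of $v$ in decreasing order until their product $v_1$ first satisfies $tv_1\ge U$, and write $v=v_1v_2$. Then $tv_1<Uz$. The only condition linking $(t,v_1)$ with $(v_2,n)$ is that the greatest prime factor of $v_2$ (taken as $1$ if $v_2=1$) is less than the least prime factor of $v_1$. So Lemma 4.3(i) applies with $r_1=tv_1$. ∎

We now construct a minorant for the primes. Call $9\log p/\log R$ the *exponent* of $p$, and define two sets.

* $\mathcal E_2$ consists of the products of two distinct primes with exponents in $(5/3,2)$.
* $\mathcal E_3$ consists of the products of three distinct primes with exponents $1+y_1$, $1+y_2$, $1+y_3$, where the $y_i$ are the sides of a triangle of perimeter less than $1$.

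Let $\mathcal N$ be the set of integers with no divisor in $[U,Uz]$, and put
$$\rho^-(r)=1_{\mathcal N}(r)\,\rho_z(r)\sum_{t\mid r,\ t<U}\big(\mu(t)-6\cdot1_{\mathcal E_2}(t)-4\cdot1_{\mathcal E_3}(t)\big).$$

This function is regular. Without the factor $1_{\mathcal N}$, that is Lemma 4.4. The part supported outside $\mathcal N$ involves integers with at most nine prime factors. Its value is determined by boundedly many inequalities between monomials in these primes and constants. Split according to which inequalities hold. In each case a specified subproduct lies in $[U,Uz]$, so Lemma 4.3(i) and the remark following it apply.

We may ignore those $r$ which are not square-free. Indeed $(x,x+y]$ contains $O(y/z)$ integers divisible by some $p^2$ with $p\ge z$, and each is counted $x^{o(1)}$ times. For $y=h_1$ the count is immediate. For $y=h$, treat $p\le x^{1/3}$ directly, and note that for larger $p$ each cofactor below $2x^{1/3}$ allows $O(1)$ values of $p$.

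**Lemma 4.5.** *If $r=R^{1+o(1)}$ is square-free, then $\rho^-(r)\le1_{\mathbb P}(r)$, with equality when $r$ is prime.*

*Proof.* We may assume that $r\in\mathcal N$ and $\rho_z(r)=1$. Let $x_1>\dots>x_j$ be the exponents of its prime factors. They exceed $1$ and have sum $9+o(1)$.

Since $U<R^{4/9}$ and $Uz>R^{5/9}$, every set of indices is of one of two kinds. It is either *light*, with product below $U$ and sum of exponents below $4$, or *heavy*, with sum of exponents above $5$. Taking complements exchanges the two kinds. Any four indices form a heavy set, so $j\le7$.

Let $\mu_0$ be the sum of $(-1)^{|S|}$ over the light sets $S$. This is the contribution of $\mu$ to $\rho^-(r)$. If $j$ is even, complementation shows that $2\mu_0$ is the sum over all sets, so $\mu_0=0$. If $j=1$, then $\mu_0=1$. If $j=3$, then $\mu_0=-2$ when all three singletons are light, and $\mu_0=0$ otherwise. If $j=7$, then $\mu_0=1-7+21-35=-20$.

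Let $j=5$, and suppose there are $n$ heavy pairs. All singletons are light, so
$$\mu_0=1-5+(10-n)-n=6-2n.$$
The pair $\{2,3\}$ is light, since otherwise $x_1>5/2$ and its complement could not be light. Hence $x_3<2$, and the heavy pairs are $\{1,2\},\dots,\{1,n+1\}$. If $n$ were $2$ or $3$, then $x_1+x_3>5$ and $x_1+x_5<4$ would give $x_3>2$. Three cases remain.

* If $n=4$, then $\mu_0=-2$.
* If $n=0$, then $\mu_0=6$. Here $x_1+x_2<4$ and $x_3+x_4+x_5>5$, so $5/3<x_3<x_2<2$. The light set $\{2,3\}$ gives a divisor in $\mathcal E_2$.
* If $n=1$, then $\mu_0=4$. Here $x_2+x_4+x_5>5$ and $x_2+x_3<4$, so $x_4+x_5>x_3+1$. The light set $\{3,4,5\}$ gives a divisor in $\mathcal E_3$.

Thus $\rho^-(r)\le0$ whenever $r$ is composite. ∎

**Lemma 4.6.** *We have $\langle\rho^-\rangle_{h_1}\ge(0.015+o(1))D/\log R$.*

*Proof.* We measure in units of $D/\log R$ and omit terms $o(1)$. By the prime number theorem, the primes contribute $1$. The products of $j$ primes with exponents in a given polytope contribute
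$$9\int\frac{dx_1\cdots dx_{j-1}}{x_1\cdots x_j},$$
taken over the part of the polytope where $x_1>\dots>x_j>1$ and $\sum x_i=9$.

We first describe the integers $r\in\mathcal N$, with $\rho_z(r)=1$, that have a divisor in $\mathcal E_2$. Let the exponents of this divisor be $a>b$, and put $y=9-a-b\in(5,17/3)$. Every other exponent $v$ has $a+b+v>4$. Hence $a+b+v>5$, that is, $v>y-4$.

* There cannot be four or more other exponents. The two smallest would satisfy $4<10-a-2b<a+v_1+v_2\le a+y/2<14/3$, giving a set that is neither light nor heavy.
* If there are three, then $j=5$ and there is no heavy pair. Otherwise $x_1>5/2$, so $x_3>5/3$ and $\{1,3\}$ is heavy. This forces $n=4$, and then $\{2,3,4\}$ is light, although its sum exceeds $13/3$.
* If there are two, the larger forms a heavy pair with $b$. So the smaller satisfies $y-4<v<4-a$.

With the proof of Lemma 4.5, this leaves six losses to estimate.

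(a) *Three light primes.* Using $9=x_1+x_2+x_3$ and symmetry, the loss is at most
$$\int_1^4\log\Big(\frac4{5-u}\Big)\frac{du}u=\frac{\pi^2}6-\log\frac54\,\log20-2\sum_{n\ge1}\frac1{5^nn^2}<0.557.$$

(b) *Five primes with four heavy pairs.* Write $x_i=1+y_i$ for $i\ge2$. Then $y_2+y_3+y_4<1<y_2+\dots+y_5$, so the last sum lies in $(1,4/3)$. Hence $x_1>11/3$ and $x_2\cdots x_5>2$. The loss is at most
$$2\cdot9\cdot\frac3{22}\cdot\frac{(4/3)^4-1}{(4!)^2}<0.010.$$

(c) *Seven primes.* The product of the exponents is at least $3$. The loss is at most $20\cdot3\cdot2^6/(6!\,7!)<0.002$.

(d) *Five primes with no heavy pair.* The terms $\mu$ and $\mathcal E_2$ together give at least $6-60=-54$. In the coordinates $d_i=x_i-x_{i+1}>0$, whose Jacobian is $5$, the region is $3d_1+6d_2+4d_3+2d_4<2$. It is therefore a simplex of volume $1/1080$. By concavity of the logarithm, the product of the exponents is least at a vertex. Its least value is $16$, at $(2,2,2,2,1)$. The loss is at most $54\cdot9/(16\cdot1080)<0.029$.

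(e) *Divisors in $\mathcal E_2$ when $j=3$ or $4$.* For given $a>b$, the remaining primes contribute at most
$$\frac9y+\int_{y-4}^{4-a}\frac{9\,dv}{v(y-v)}=\frac9y\Big(1+\log\frac{4(4-a)}{(5-b)(y-4)}\Big)\le g(y),$$
where
$$g(y)=\frac9y\Big(1+\log\frac{2.8}{y-4}\Big).$$
The function $g$ is decreasing and convex on $[5,17/3]$, with $g(5)<3.66$ and $g(17/3)<2.42$. The mean of $y$ with respect to $da\,db/(ab)$ is at least $16/3$. Comparing $g$ with its chord, we see that the mean of $g$ is at most $3.04$. The loss is at most $6\cdot3.04\cdot\frac12\log^2(6/5)<0.304$.

(f) *Divisors in $\mathcal E_3$.* Here we drop the condition $r\in\mathcal N$. If the triangle has perimeter $t$, the cofactor contributes at most $9\omega(6-t)$, where $\omega$ is Buchstab's function. It is classical that $\omega(u)<0.57$ for $u\ge2$. The triangles with decreasing sides and perimeter below $t$ have volume $t^3/144$, and $\prod(1+y_i)\ge1+t$ at perimeter $t$. The loss is at most
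$$4\cdot9\cdot0.57\int_0^1\frac{t^2\,dt}{48(1+t)}=0.4275\,\big(\log2-\tfrac12\big)<0.083.$$

The six bounds sum to $0.985$. ∎

*Proof of Theorem 4.2.* By Lemma 4.5, the regularity of $\rho^-$ and Lemma 4.6,
$$\langle1_{\mathbb P}\rangle_h\ge\langle\rho^-\rangle_h-o(D/L)\ge(0.015+o(1))\frac D{\log R}>0 .$$
So $(x,x+h]$ contains an integer $dr$ in which $r$ is a prime of size $x^{9/10-2\varepsilon+o(1)}>x^\theta$. ∎

# 5. Some Open Problems

> *"Everything's got a moral, if only you can find it."*

**Problem 1.** Theorem 3.1 needs several small prime factors, and a further factor within $x^{o(1)}$ of $\sqrt x$. Can these requirements be removed, perhaps with the help of the Riemann hypothesis? They are what keeps the method from reaching Legendre's conjecture.

**Problem 2.** Does Theorem 4.2 hold for every $\theta<1$? We have not used the additional Type I information behind the larger exponents in [18] and [21].

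**Problem 3.** Reduce the number eleven in Theorem 4.1. Is there a product of exactly two primes between any large consecutive squares?

**Problem 4.** Prove a version of Theorem 3.1 for $h=x^{1/2-c}$ with a fixed $c>0$. Condition (2.1) is the present obstacle.

**Problem 5.** Find numerical thresholds for Theorems 4.1 and 4.2, as was done for cubes in [7].
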